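\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\J}{\mathcal J}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Gibbs measures and limit periodic Jacobi matrices]
{Gibbs measures on Julia sets of polynomials and limit periodic Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Jacobi matrix of a Gibbs measure on the real Julia set of an
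expanding polynomial $R$ of degree $N$. For every real analytic potential
$\varphi$ its entries are shown to be asymptotic to continuous functions on the
$N$-adic integers. They are exactly limit periodic if and only if the pressure
satisfies $P(\varphi)+P(-\varphi-2\log|R'|)\le0$. This holds for the Hausdorff
measure of the Julia set, and for all potentials $-t\log|R'|$ with $0\le t\le2$.
For the polynomial of the Sierpi\'nski gasket it fails when $t$ is large.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we describe the one dimensional operators whose spectral measures
are Gibbs measures on real Julia sets. Such Julia sets govern the spectra of
Laplacians on many symmetric fractals. Teplyaev \cite{T} attached a zeta function
to the underlying polynomial, and found that the Sierpi\'nski gasket behaves
spectrally like a union of one dimensional objects. The meromorphic continuation
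of these zeta functions, and of the spectral zeta functions of symmetric
fractals, is now understood \cite{DGV,Ka}. Much less is known about the one
dimensional operators that a polynomial defines by itself.

Let $R$ be an expanding polynomial of degree $N$ with real Julia set $\J$. A
probability measure $\mu$ on $\J$ with infinite support is the spectral measure
of a Jacobi matrix. Its entries are the coefficients in the recurrence
\begin{equation}\label{rec}
xp_m=a_{m+1}p_{m+1}+b_mp_m+a_mp_{m-1},\qquad a_0=0,
\end{equation}
for the orthonormal polynomials of $\mu$. A sequence is limit periodic if it is a
uniform limit of periodic sequences. For the balanced measure of $z^2-\lambda$
with large $\lambda$, limit periodicity of the coefficients was discovered in
\cite{BBM}; see also \cite{BGH}. Bellissard conjectured it for the balanced
measure of every expanding polynomial (see \cite{BGVY}), and Peherstorfer,
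Volberg and Yuditskii \cite{PVY1} proved it when the critical values are
sufficiently far from $\J$. These results rest on the exact identity
$p_{Nm}=\pm p_m\circ R$. The identity is lost for general Gibbs measures, and in
particular for the Hausdorff measure of $\J$. Gibbs measures with weights
$|R'|^{-t}$ were considered in \cite{VY,PVY2} as part of a noncommutative
Perron--Frobenius--Ruelle theory. Those papers obtain uniform Lipschitz
estimates, but not almost periodicity. Asymptotic almost periodicity has also
been conjectured, on numerical grounds, for self-similar measures on Cantor sets
\cite{M,KS}.

Our main result (Theorem~\ref{thmAsym}) is the following. Let $\mu$ be the Gibbs
measure of any real analytic potential $\varphi$, as defined in
Section~\ref{s2}. Then there are continuous functions $\ba,\bb$ on the ring $\Z_N$
of $N$-adic integers such that
\begin{equation}\label{main1}
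a_m-\ba(m)\to0,\qquad b_m-\bb(m)\to0\qquad\text{as }m\to\infty.
\end{equation}
No lower bound on the expansion of $R$ and no smallness of $\varphi$ is assumed.
Moreover (Theorem~\ref{thmExact}), the coefficients themselves are limit
periodic if and only if
\begin{equation}\label{main2}
\Theta(\varphi):=P(\varphi)+P(-\varphi-2\log|R'|)\le0,
\end{equation}
where $P$ is the topological pressure. In that case the differences in
\eqref{main1} vanish identically.

In Section~\ref{s6} we verify \eqref{main2} for $\varphi=-t\log|R'|$,
$0\le t\le2$. Thus \emph{the Hausdorff measure on $\J$ has a limit periodic
Jacobi matrix}. The balanced measure is the special case $t=0$. We also show that
both alternatives occur for the polynomial $z(5-4z)$ of the Sierpi\'nski gasket.

The first step of the proof (Section~\ref{s3}) replaces the missing identity by a
$2\times2$ analytic matrix that relates the orthogonal polynomials of degrees
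near $m$ and near $m/N$. Iteration produces a non-stationary Ruelle operator on
matrix valued functions. In Section~\ref{s4} we prove that it has only one
positive bounded eigenmeasure, up to a factor. The decisive fact is that $R'$
changes sign across every gap of $R^{-1}(I)$, where $I$ is the convex hull of
$\J$. In Section~\ref{s5} we join two limits of the Jacobi matrix by an upper and
by a lower triangular operator. Uniqueness forces these operators to be
proportional, and so the two limits coincide.

Several of the tools come from elsewhere. The matrix $Y_m$ below is that of
Fokas, Its and Kitaev \cite{FIK}. Matrix Ruelle operators were used in \cite{ELY}
to study the spectral measures of the limit periodic matrices of quadratic
polynomials. Lemma~\ref{lemDF} is an inequality of Doeblin--Fortet type, and the
triangular operators are analogs of the Gelfand--Levitan transformation operators.

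\section{Gibbs measures and Jacobi matrices}\label{s2}

This section fixes notation and collects standard facts, for which we refer to
\cite{Br,Bo,PU,ST}.

Let $R$ be a real polynomial of degree $N\ge2$ with leading coefficient $A$ and
real Julia set $\J$, and let $I$ be the convex hull of $\J$. We assume that $R$ is
\emph{expanding}, that is, no critical value lies in $I$. Then $R^{-1}(I)$ consists
of disjoint intervals $I_1,\dots,I_N\subset I$, numbered from left to right, with
inverse branches $g_j:I\to I_j$. The derivative $R'$ has opposite signs on $I_j$
and $I_{j+1}$. The two ends of the gap between them are mapped to the same
endpoint of $I$. For a word $w=j_1\dots j_n$ in $W_n=\{1,\dots,N\}^n$ put
$g_w=g_{j_1}\circ\dots\circ g_{j_n}$ and $I_w=g_w(I)$. Since $\J$ has Lebesgue
measure zero and the distortion is bounded,
\begin{equation}\label{length}
\sum_{w\in W_n}\max_I|g_w'|\to0 .
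\end{equation}
Let $G$ be the Green function of $\C\setminus I$ with pole at infinity, extended
by zero to $I$, and let $E_r$ be the filled ellipse $\{G\le r\}$. The function
$G\circ R/N$ is the Green function of $\C\setminus R^{-1}(I)$, and so
\begin{equation}\label{green}
G\circ R\ge NG,\qquad R^{-1}(E_r)\subset E_{r/N}.
\end{equation}

For a H\"older function $\psi$ on $\J$ let
$L_\psi h=\sum_j(e^{\psi}h)\circ g_j$.

\begin{theorem*}[Ruelle; see \cite{Bo,PU}]
There are a number $P(\psi)$, a probability measure $\mu_\psi$ with support $\J$,
and a continuous function $\chi_\psi>0$, such that
$L_\psi^*\mu_\psi=e^{P(\psi)}\mu_\psi$ and
$e^{-nP(\psi)}L_\psi^nh\to\chi_\psi\int h\,d\mu_\psi$ uniformly for every
$h\in C(\J)$. For $w\in W_n$ and $x\in I_w\cap\J$, the mass $\mu_\psi(I_w)$ is
comparable to $\exp\big(\sum_{k<n}\psi(R^kx)-nP(\psi)\big)$.
\end{theorem*}

\begin{definition}
From now on $\varphi$ is a real analytic function on $R^{-1}(I)$, and
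$\mu=\mu_\varphi$ is its \emph{Gibbs measure}. The \emph{dual potential} is
$\varphi^*=-\varphi-2\log|R'|$. We write $\mu^*=\mu_{\varphi^*}$,
$\Theta=P(\varphi)+P(\varphi^*)$ and $\rho=e^{\varphi-P(\varphi)}$.
\end{definition}

The potential $\log\rho$ has pressure $0$, the potential $-\log(\rho R'^2)$ has
pressure $\Theta$, and
\begin{equation}\label{selfsim}
\int h\,d\mu=\sum_j\int(\rho h)\circ g_j\,d\mu .
\end{equation}
We fix $r>0$ so small that $E_{2r}$ contains no critical value and $\varphi$ is
analytic on $R^{-1}(E_{2r})$. We put $D=E_r$ and $D_0=E_{r/N}$, so that
$g_j(D)\subset D_0$. Constants, including those implied by $\lesssim$ and
$\asymp$, depend only on $R$, $\varphi$, $r$ and the compact sets mentioned,
unless we say otherwise.

Let $p_m=\gamma_mx^m+\dots$, $\gamma_m>0$, be the orthonormal polynomials of
$\mu$, so that $a_m=\gamma_{m-1}/\gamma_m$. The functions
$$
q_m(z)=\int\frac{p_m(x)\,d\mu(x)}{z-x}=\gamma_m^{-1}z^{-m-1}+\dots
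$$
satisfy \eqref{rec} for $m\ge1$, and $p_mq_{m-1}-q_mp_{m-1}=1/a_m$. By
orthogonality,
\begin{equation}\label{orth}
Q(z)q_m(z)=\int\frac{Q(x)p_m(x)\,d\mu(x)}{z-x}\qquad\text{if }\deg Q\le m .
\end{equation}
Both $p_mq_m$ and $p_{m-1}/(a_mp_m)$ are Cauchy transforms of probability
measures on $I$. Hence on compact subsets of $\C\setminus I$, uniformly in $m$,
\begin{equation}\label{ratio}
|p_mq_m|\asymp1,\qquad |p_{m-1}|\asymp a_m|p_m| .
\end{equation}

Finally, $\Z_N=\varprojlim\Z/N^n\Z$. For $\omega\in\Z_N\setminus\{0\}$ we denote
by $v(\omega)$ the largest $n$ such that $N^n$ divides $\omega$. The restriction to
the integers of a continuous function on $\Z_N$ is limit periodic.

\section{Renormalization of orthogonal polynomials}\label{s3}

\begin{lemma}\label{lemGrowth}
Let $Ns\le k<N(s+1)$. Then $\gamma_k\asymp|A|^s\gamma_s$. If $R(z)$ lies in a
compact subset of $\C\setminus I$, then
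$$
|p_k(z)|\lesssim|p_s(R(z))|,\qquad |q_k(z)|\lesssim|q_s(R(z))| .
$$
In particular, there is $c\in(0,1)$ such that for $m,s\ge1$
\begin{equation}\label{abounds}
a_m\asymp1\ \text{ if }N\nmid m,\qquad a_{Ns}\asymp a_s,\qquad a_m\ge c^{v(m)+1}.
\end{equation}
\end{lemma}

\begin{proof}
A polynomial of degree less than $N(s+1)$ can be written as
$Q=\sum_{i<N}x^i\,Q_i\circ R$ with $\deg Q_i\le s$. The Vandermonde matrix of the
points $g_j(y)$ is invertible uniformly in $y\in I$. So \eqref{selfsim} gives
$\|Q\|^2\asymp\sum_i\|Q_i\|^2$ in $L^2(\mu)$. Taking $Q=p_k$ and comparing leading
coefficients we get $\gamma_k\lesssim|A|^s\gamma_s$. Taking
$Q=x^{k-Ns}\,p_s\circ R$ we get the opposite inequality. This implies
\eqref{abounds}.

For $Q=p_k$ we have $|Q_i(y)q_s(y)|\lesssim1$ by \eqref{orth}, and so
$|Q_i(y)|\lesssim|p_s(y)|$ by \eqref{ratio}. This is the bound for $p_k$. Applying
\eqref{orth} to $q_k$ and $Q=p_s\circ R$ gives $|q_k(z)p_s(R(z))|\lesssim1$, which
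is the bound for $q_k$.
\end{proof}

We shall pass from the index $m$ to an integer next to $m/N$. The entries $a_s$
may be small when $s$ is highly divisible by $N$, and it is important to round
toward such indices.

\begin{definition}
For $m\in\Z$ let $f(m)=\lceil m/N\rceil$ if this number is divisible by $N$, and
let $f(m)=\lfloor m/N\rfloor$ otherwise.
\end{definition}

We have $f(m+N^2t)=f(m)+Nt$, and $f(m)=0$ if and only if $|m|<N$. Thus $f$ extends
continuously to $\Z_N$, and $Nf(\omega)-\omega$ is always an integer of absolute
value less than $N$. Every integer is eventually mapped to $0$. If
$\omega\notin\Z$, then no iterate $f^l(\omega)$ is an integer, and infinitely many
of them are not divisible by $N$.

For $m\ge1$ define the columns $\bp_m=(p_m,p_{m-1})^T$, $\bq_m=(q_m,q_{m-1})^T$ and
the matrix $Y_m=(\bp_m\ \bq_m)$, which has determinant $1/a_m$. If $s=f(m)\ge1$,
put
$$
B_m=Y_m\begin{pmatrix}\sqrt\rho&0\\0&1/(\sqrt\rho\,R')\end{pmatrix}
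(Y_s\circ R)^{-1}.
$$
In other words,
\begin{equation}\label{B}
\sqrt\rho\,\bp_m=B_m\,(\bp_s\circ R),\qquad
\bq_m=\sqrt\rho\,R'B_m\,(\bq_s\circ R),\qquad
\det B_m=\frac{a_s}{a_mR'} .
\end{equation}

\begin{lemma}\label{lemB}
The matrix $B_m$ is analytic on $R^{-1}(E_{2r})$, real on the real axis, and
bounded uniformly in $m$. If $N\mid m$, its off-diagonal entries are $O(a_s)$. If
$N\nmid m$, one of its columns, determined by $m\bmod N^2$, is $O(a_s)$.
\end{lemma}

\begin{proof}
The matrix $Y_m$ is a polynomial matrix of constant determinant multiplied on the
right by $\left(\begin{smallmatrix}1&q_0\\0&1\end{smallmatrix}\right)$. So for
analyticity it suffices that $q_0-\rho R'\,(q_0\circ R)$ be analytic on
$g_j(E_{2r})$. By \eqref{selfsim}, up to an analytic term this function is
$$
\int\Big(\frac{\rho(g_j(y))}{z-g_j(y)}-\frac{\rho(z)R'(z)}{R(z)-y}\Big)d\mu(y),
$$
and the singularity of the integrand is removable.

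Let $k\in\{m,m-1\}$. The row of $B_m$ that corresponds to $k$ is
$$
a_s\Big(\sqrt\rho\,p_kq_{s-1}-\frac{q_kp_{s-1}}{\sqrt\rho\,R'},\ \
\frac{q_kp_s}{\sqrt\rho\,R'}-\sqrt\rho\,p_kq_s\Big),
$$
where the functions with indices $s$ and $s-1$ are evaluated at $R(z)$. The number
$\lfloor k/N\rfloor$ equals $s$ or $s-1$. By Lemma~\ref{lemGrowth} and
\eqref{ratio}, on $R^{-1}(\partial E_{2r})$ the row is $(O(1),O(a_s))$ in the first
case and $(O(a_s),O(1))$ in the second. The two rows belong to different cases
exactly when $N\mid m$. The maximum principle completes the proof.
\end{proof}

A \emph{row} is a function $e=(e_1,e_2)$. Analytic rows are always assumed real on
the real axis. For a nonnegative matrix measure $\Lambda$ on $\J$ we write
$\|e\|_\Lambda^2=\int e\,d\Lambda\,e^T$, and $\|e\|_E$ is the supremum of $|e|$ on a
set $E$. Let $J_m$ be the Jacobi matrix of $\mu$ shifted so that the site $m$
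becomes the site $0$. Its spectral matrix measure for the vectors
$\delta_0,\delta_{-1}$ is $M_m=\bp_m\bp_m^T\mu$.

Define $K_je=(eB_m)\circ g_j$. For $w=j_1\dots j_l$ let $K_w=K_{j_l}\cdots K_{j_1}$,
where the successive factors are formed with $B_m,B_{f(m)},B_{f^2(m)},\dots$. By
\eqref{selfsim} and \eqref{B},
\begin{equation}\label{isom}
\|e\|_{M_m}^2=\sum_j\|K_je\|^2_{M_{f(m)}} .
\end{equation}

\begin{lemma}\label{lemInterp}
Let $J$ be one of the matrices $J_m$ or an entrywise limit of them. Let $\tilde a_k$
be its entry joining the sites $k-1$ and $k$, and let $M$ be its spectral matrix
measure for $\delta_0,\delta_{-1}$. Let $0\le r_1<r_2$, and suppose that
$\tilde a_k\ge\delta>0$ for $0<|k|\le d$. Then every row analytic on $E_{r_2}$
satisfies
$$
\|e\|_{E_{r_1}}\le Ce^{-cd}\|e\|_{E_{r_2}}+C(d,\delta)\|e\|_M,
$$
where $C,c>0$ do not depend on $d$ and $\delta$. In particular, if $\tilde a_k>0$
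for all $k\ne0$, then a nonzero row analytic near $I$ has $\|e\|_M>0$.
\end{lemma}

\begin{proof}
Truncation of the Chebyshev series approximates $e$ on $E_{r_1}$ by a polynomial
row of degree $d$ with error at most $Ce^{-cd}\|e\|_{E_{r_2}}$. So it is enough to
treat polynomial rows of degree $d$. For these,
$\|e\|_M=\|e_1(J)\delta_0+e_2(J)\delta_{-1}\|$. The vectors $J^k\delta_0$ and
$J^k\delta_{-1}$, $0\le k\le d$, are obtained from the vectors $\delta_k$ and
$\delta_{-1-k}$ by a bounded triangular matrix. Its diagonal entries are
$\tilde a_1\cdots\tilde a_k$ and $\tilde a_{-1}\cdots\tilde a_{-k}$. Hence the
coefficients of $e$ are bounded by $C(d,\delta)\|e\|_M$. For the last statement let
$d\to\infty$.
\end{proof}

Note that no lower bound on $\tilde a_0$ was needed.

\begin{lemma}\label{lemDF}
There are $C$ and $\theta<1$ such that, whenever $f^l(m)\ge1$ and $e$ is analytic
on $D_0$,
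\begin{equation}\label{DF}
\sum_{w\in W_l}\|K_we\|_{D_0}^2\le C\theta^l\|e\|_{D_0}^2+C\|e\|^2_{M_m}.
\end{equation}
\end{lemma}

\begin{proof}
Denote the left side by $S_l$. Since $g_j(D)\subset D_0$, Lemma~\ref{lemB} gives
$$
S_l\le\sum_{w\in W_l}\|K_we\|_D^2\le C_0S_{l-1}
$$
with some $C_0\ge1$. Fix $n\ge1$ and put $d=N^n-1$. Call $s$ \emph{good} if none of
the numbers $s+k$, $0<|k|\le d$, is divisible by $N^{2n+1}$. If $f^l(m)$ is good,
then \eqref{abounds}, \eqref{isom} and Lemma~\ref{lemInterp} give
$$
S_l\le Ce^{-cd}S_{l-1}+C_n\|e\|^2_{M_m},
$$
with $C,c$ independent of $n$.

If $s$ is not good, then $s=t+k$ with $N^{2n+1}\mid t$ and $|k|<N^n$. Then
$|f^n(k)|\le1$ and $f^{n+1}(k)=0$. So $f^{n+1}(s)=t/N^{n+1}$ is a multiple of $N^n$,
and is therefore good. Thus any $n+2$ consecutive iterates include a good one, and
$$
S_{l+n+2}\le CC_0^{n+2}e^{-cd}S_l+C_n'\|e\|_{M_m}^2 .
$$
For large $n$ the coefficient of $S_l$ is less than $1/2$, which proves \eqref{DF}.
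\end{proof}

\section{Limit chains and their states}\label{s4}

\begin{definition}
Suppose that $m\to\infty$ along a sequence such that $m\to\omega$ in $\Z_N$ and, for
every $l\ge0$,
$$
J_{f^l(m)}\to J^{(l)}\ \text{ entrywise},\qquad
B_{f^l(m)}\to B^{(l)}\ \text{ uniformly on }R^{-1}(D).
$$
We call $X=\big(\omega,(J^{(l)},B^{(l)})_{l\ge0}\big)$ a \emph{chain} with
\emph{address} $\omega$. Its \emph{shift} $\tau X$ is obtained by deleting the level
$l=0$, and has address $f(\omega)$. The chain is \emph{connected} if all
off-diagonal entries $a^{(0)}_k$ of $J^{(0)}$ are positive.
\end{definition}

By Lemma~\ref{lemB}, every sequence $m\to\infty$ has a subsequence that defines a
chain. The set of chains is compact and invariant under $\tau$. The spectral matrix
measure $M^{(l)}$ of $J^{(l)}$ is the weak limit of $M_{f^l(m)}$, and so it is
carried by $\J$. We define $K_j$ and $K_w$ by means of the matrices $B^{(l)}$; then
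\eqref{isom} and \eqref{DF} hold for chains.

By \eqref{abounds}, $a^{(0)}_k>0$ unless $\omega+k=0$. In particular a chain with
$\omega\notin\Z$ is connected. Also, $X$ is connected if and only if $\tau X$ is. In
a connected chain
\begin{equation}\label{det}
\det B^{(l)}=\frac{a_0^{(l+1)}}{a_0^{(l)}R'}\ne0 .
\end{equation}

\begin{lemma}\label{lemSplit}
Let $X$ have address $0$ and $a_0^{(0)}=0$. Then $J^{(0)}$ is the direct sum of the
Jacobi matrix of $\mu$ on the sites $0,1,\dots$ and the Jacobi matrix of $\mu^*$ on
the sites $-1,-2,\dots$. Along the sequence that defines $X$ we have
$a_m^2/a_{m/N}^2\to e^\Theta$.
\end{lemma}

\begin{proof}
By \eqref{abounds} we have $a_0^{(l)}=0$ for all $l$. So $M^{(l)}$ is diagonal, and
by Lemma~\ref{lemB} so is $B^{(l)}$. Write $m=Ns$. By Lemma~\ref{lemGrowth} the
functions
$$
p_m/(p_s\circ R),\qquad q_{m-1}/(q_{s-1}\circ R)
$$
are analytic and locally uniformly bounded outside $R^{-1}(I)$, including the point
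at infinity. By \eqref{B} and \eqref{ratio}, near $R^{-1}(I)$ they converge to
$B^{(0)}_{11}/\sqrt\rho$ and $\sqrt\rho\,R'B^{(0)}_{22}$, which are analytic across
$R^{-1}(I)$. By Liouville's theorem these limits are constants. The same holds on
every level, and so
$$
B^{(l)}=\operatorname{diag}\big(c_l\sqrt\rho,\ c_l'/(\sqrt\rho\,R')\big).
$$
By \eqref{isom}, the probability measure $M_{11}^{(l)}$ is a multiple of
$(L_\varphi^*)^nM_{11}^{(l+n)}$ for every $n$. Ruelle's theorem gives
$M_{11}^{(l)}=\mu$, and then $c_l^2=1$. In the same way $M_{22}^{(l)}=\mu^*$ and
$c_l'^2=e^{-\Theta}$. This identifies both halves of $J^{(0)}$. Finally,
$a_s/a_m=R'\det B_m\to c_0c_0'$.
\end{proof}

\begin{definition}
A \emph{state} of a chain is a sequence of nonnegative real symmetric $2\times2$
matrix measures $\Lambda^{(l)}$ on $\J$ such that
$\sup_l\tr\Lambda^{(l)}(\J)<\infty$ and
$\|e\|^2_{\Lambda^{(l)}}=\sum_j\|K_je\|^2_{\Lambda^{(l+1)}}$ for all continuous real
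rows $e$.

A chain $X$ is \emph{admissible} if it is connected and some limit point of the
sequence $\tau^lX$ is connected or has a nonzero address.
\end{definition}

The sequence $(M^{(l)})$ is a state. Every chain with $\omega\notin\Z$ is
admissible, because infinitely many $f^l(\omega)$ are not divisible by $N$.

\begin{theorem}\label{thmUnique}
Every state of an admissible chain is a constant multiple of $(M^{(l)})$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be a state. Replacing it by $\Lambda+M$, we may assume that
$\Lambda^{(l)}\ge M^{(l)}$. Let $H_l$ be the real Hilbert space $L^2(\Lambda^{(l)})$.
The sets $g_j(\J)$ are disjoint and $B^{(l)}$ is invertible, so $(K_1,\dots,K_N)$ is
a unitary operator from $H_l$ onto $H_{l+1}^N$. Define $F_l$ on $H_l$ by
$\langle F_le,e'\rangle=\int e\,dM^{(l)}e'^T$. Then $0\le F_l\le1$, the operator $F_l$
commutes with multiplication by continuous functions, and $K_jF_l=F_{l+1}K_j$.

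We have to show that $F_0$ is a scalar. Suppose it is not. Then there is a Borel
set $S$ such that the projections $\Pi_l=\mathbf 1_S(F_l)$ satisfy $\Pi_0\ne0,1$.
They also satisfy $K_j\Pi_l=\Pi_{l+1}K_j$.

\smallskip\noindent\emph{Step 1: two orthogonal analytic rows.}
Given $\varepsilon>0$, choose a polynomial row $e$ of norm one in $H_0$ with
$\|(1-\Pi_0)e\|\le\varepsilon$. For all large $l$, by \eqref{DF},
$$
\sum_{w\in W_l}\|K_we\|_{H_l}^2=1,\quad
\sum_{w\in W_l}\|(1-\Pi_l)K_we\|_{H_l}^2\le\varepsilon^2,\quad
\sum_{w\in W_l}\|K_we\|_{D_0}^2\le C_1,
$$
where $C_1$ does not depend on $\varepsilon$. Hence a suitable $K_we$, after
normalization, is a unit vector $\hat e\in H_l$ with
$$
\|(1-\Pi_l)\hat e\|_{H_l}^2\le2\varepsilon^2,\qquad \|\hat e\|^2_{D_0}\le2C_1 .
$$
In the same way we find $\hat e'$, with $\Pi_l$ in place of $1-\Pi_l$. If $h$ is
continuous and $|h|\le1$, then $hF_{l+k}$ is a contraction commuting with
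$\Pi_{l+k}$. So for all $w,w'\in W_k$
$$
\Big|\int h\,(K_w\hat e)\,dM^{(l+k)}(K_{w'}\hat e')^T\Big|\le4\varepsilon .
$$
The masses of $\Lambda^{(l)}$ are bounded. Therefore
$\max_{w\in W_k}\|K_w\hat e\|_{\J}$ and $\max_{w\in W_k}\|K_w\hat e'\|_{\J}$ are bounded
below by a positive number that depends on $k$, but not on $\varepsilon$ or $l$.

Now let $\varepsilon\to0$ and $l\to\infty$ so that $\tau^lX$ tends to the limit point
in the definition of admissibility. By Montel's theorem we may assume that $\hat e$
and $\hat e'$ converge in the interior of $D_0$. For the rest of the proof all
notation refers to the limit chain, and the limit rows are called $e$ and $e'$. We
have obtained that
\begin{equation}\label{perp}
(K_we)\,M^{(k)}(K_{w'}e')^T=0\quad\text{as a measure, for all $k$ and }w,w'\in W_k,
\end{equation}
and that for every $k$ some $K_we$ and some $K_{w'}e'$ are not identically zero.

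\smallskip\noindent\emph{Step 2: the limit chain is not connected.}
In this case its address $\omega$ is a nonzero integer. Let $k$ be the first number
with $f^k(\omega)=0$. Then $N\nmid f^{k-1}(\omega)$ and $a_0^{(k)}=0$, while the other
off-diagonal entries of $J^{(k)}$ are positive. By Lemma~\ref{lemB}, one column of
$B^{(k-1)}$ vanishes. So there are $w,w'\in W_k$ with $K_we=hu$ and $K_{w'}e'=h'u$,
where $u$ is $(1,0)$ or $(0,1)$ and $h,h'$ are nonzero analytic functions. By
\eqref{perp} the row $hh'u$ has zero norm with respect to $M^{(k)}$. This
contradicts Lemma~\ref{lemInterp}.

\smallskip\noindent\emph{Step 3: the limit chain is connected.}
Now all the rows $K_we$ and $K_we'$ are nonzero. Let $w,\tilde w\in W_k$, and let
$\Delta$ be the determinant of the matrix with rows $K_we$ and $K_{\tilde w}e$. By
\eqref{perp}, the row $\Delta\,K_we'$ has zero norm with respect to $M^{(k)}$. So
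$\Delta\equiv0$ by Lemma~\ref{lemInterp}. Thus
\begin{equation}\label{parallel}
K_{\tilde w}e=\vartheta\,K_we,
\end{equation}
where $\vartheta$ is meromorphic near $I$ and real on the real axis.

By \eqref{orth},
$$
\bq_m\bp_m^T=\int\frac{dM_m(x)}{z-x}+\frac1{a_m}\begin{pmatrix}0&0\\1&0\end{pmatrix}.
$$
Let $Z^{(l)}$ be defined by the right side, with $M^{(l)}$ and $a_0^{(l)}$ in place of
$M_m$ and $a_m$. It is a limit of matrices of rank one, so $\det Z^{(l)}=0$. Put
$\Phi=eZ^{(0)}e^T$ and $\Psi=e'Z^{(0)}e'^T$. These functions are analytic on the
connected set $\operatorname{int}D_0\setminus\J$ and real on the real axis. Up to
terms analytic across $\J$, they are the Cauchy transforms of $eM^{(0)}e^T$ and
$e'M^{(0)}e'^T$. These measures are nonzero by Lemma~\ref{lemInterp}, so neither
function vanishes identically. On the other hand,
$$
\Phi\Psi=(eZ^{(0)}e'^T)(e'Z^{(0)}e^T),
$$
and both factors on the right are analytic across $\J$ by \eqref{perp}. Therefore
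$\Phi$ has only finitely many zeros in $I\setminus\J$.

By \eqref{B}, for $w\in W_k$ and $y\notin I$ close to $I$,
\begin{equation}\label{Phi}
\Phi(g_w(y))=(R^k)'(g_w(y))\cdot\big((K_we)Z^{(k)}(K_we)^T\big)(y).
\end{equation}
Let $U$ be the open gap between $I_1$ and $I_2$. Take any $w_0\in W_{k-1}$, and put
$w=w_01$ and $\tilde w=w_02$. Choose a real $y\notin I$ close to the common image of
the ends of $U$, and not a pole of $\vartheta$. Then $g_w(y)$ and $g_{\tilde w}(y)$ lie
in $g_{w_0}(U)$, and $(R^k)'$ has opposite signs at these two points. By
\eqref{parallel} and \eqref{Phi},
$$
\Phi(g_w(y))\,\Phi(g_{\tilde w}(y))\le0 .
$$
So $\Phi$ vanishes somewhere in $g_{w_0}(U)$. These intervals, for all words $w_0$,
are disjoint from each other and from $\J$. Hence $\Phi$ has infinitely many zeros
in $I\setminus\J$, a contradiction.
\end{proof}

\begin{corollary}\label{corScalar}
Let $X$ be admissible. Let $T_l$ be uniformly bounded operators on the real spaces
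$L^2(M^{(l)})$ that commute with multiplication by continuous functions and satisfy
$T_l=\sum_jK_j^*T_{l+1}K_j$. Then $T_0$ is a scalar.
\end{corollary}

\begin{proof}
We can write $\langle T_le,e'\rangle=\int e\,d\Lambda^{(l)}e'^T$ with real matrix
measures $\Lambda^{(l)}$ of uniformly bounded variation. Their symmetric parts become
a state when a large multiple of $M^{(l)}$ is added, and so they are proportional to
$M^{(l)}$. The antisymmetric part of $\Lambda^{(l)}$ is given by one signed measure
$\alpha_l$. By \eqref{det}, for $w\in W_l$ the restriction of $\alpha_0$ to $I_w$ is
the image under $g_w$ of $(a_0^{(l)}/a_0^{(0)})\,g_w'\,\alpha_l$. Letting $l\to\infty$
and using \eqref{length}, we get $\alpha_0=0$.
\end{proof}

\section{Limit periodicity}\label{s5}

\begin{lemma}\label{lemCompare}
Suppose that $s=f^n(m)\ge1$, $s'=f^n(m')\ge1$, $m-m'=N^n(s-s')$, and
$a_s,a_{s'}\ge\delta>0$.
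\begin{enumerate}
\item We have $a_m\asymp a_{m'}$, with constants that depend on $\delta$ but not on
$m,m',n$.
\item Let $\delta$ be fixed, and let $n,m,m'\to\infty$ along a sequence on which $m$
and $m'$ define admissible chains $X$ and $X'$. Then $J^{(0)}=J'^{(0)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Primes will mark the objects built from $m'$. Let $\Gamma=\partial D_0$,
$\lambda=p_s/p_{s'}$, and
$$
N^+=\lambda\,\bq_s\bp_{s'}^T,\qquad N^-=\lambda^{-1}\bp_s\bq_{s'}^T .
$$
By \eqref{ratio} these matrices are $O(1/\delta)$ on $\Gamma$. For $0\le l\le n$ define
matrix measures $\Omega^\pm_l$ and $\Lambda_l$ on $R^{-(n-l)}(\Gamma)$ by
\begin{align*}
\int e\,d\Omega_l^\pm\,e'^T&=\frac1{2\pi i}\sum_{w\in W_{n-l}}\oint_\Gamma
(K_we)\,N^\pm\,(K_w'e')^T\,dy,\\
\int e\,d\Lambda_l\,\bar e^{\,T}&=\sum_{w\in W_{n-l}}\oint_\Gamma|K_we|^2\,|dy| .
\end{align*}
Here $e,e'$ are continuous complex rows, and $K_w$, $K'_w$ start from the indices
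$f^l(m)$, $f^l(m')$. Define $\Lambda_l'$ in the same way. By Lemma~\ref{lemDF} the
masses of $\Lambda_l$ and $\Lambda'_l$ are uniformly bounded, and by the
Cauchy--Schwarz inequality
\begin{equation}\label{CS}
\Big|\int e\,d\Omega_l^\pm\,e'^T\Big|^2\le\frac C{\delta^2}
\int e\,d\Lambda_l\,\bar e^{\,T}\int e'\,d\Lambda_l'\,\bar e'^{\,T}.
\end{equation}

Let $e_{[k]}$ be the polynomial row, given by \eqref{rec}, for which
$e_{[k]}\bp_m=p_{m+k}$ and $e_{[k]}\bq_m=q_{m+k}$. Thus $e_{[0]}=(1,0)$ and
$e_{[-1]}=(0,1)$. Put $\Omega^\pm(k,k')=\int e_{[k]}\,d\Omega_0^\pm\,e'^{\,T}_{[k']}$. By
\eqref{B},
\begin{align*}
\Omega^+(k,k')&=\frac1{2\pi i}\oint q_{m+k}\,p_{m'+k'}\,(\lambda\circ R^n)\,dz,\\
\Omega^-(k,k')&=\frac1{2\pi i}\oint p_{m+k}\,q_{m'+k'}\,(\lambda\circ R^n)^{-1}dz,
\end{align*}
where the contour is $R^{-n}(\Gamma)$. The integrands are analytic outside
$R^{-n}(I)$, and $\lambda\circ R^n\sim\beta z^{m-m'}$ at infinity for some real
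$\beta\ne0$. Taking residues at infinity, we obtain
\begin{equation}\label{tri}
\begin{gathered}
\Omega^+(k,k')=0\ \text{ for }k>k',\qquad \Omega^-(k,k')=0\ \text{ for }k<k',\\
\Omega^\pm(k,k)=d_k^{\pm1},\qquad d_k=\beta\,\gamma_{m'+k}/\gamma_{m+k}.
\end{gathered}
\end{equation}
By \eqref{CS} the numbers $d_0^{\pm1}$ and $d_{-1}^{\pm1}$ are $O(1/\delta)$. Since
$d_0/d_{-1}=a_m/a_{m'}$, this proves (1).

To prove (2), pass to a subsequence along which all the measures converge weakly
for each $l$. The limits are carried by $\J$. The limits of $\Omega_l^\pm$ are real,
by symmetry under complex conjugation. The real parts of the limits of $\Lambda_l$
and $\Lambda'_l$ are states of $X$ and $X'$. By Theorem~\ref{thmUnique} they are
multiples of $M^{(l)}$ and $M'^{(l)}$. So \eqref{CS} shows that the limits of
$\Omega_l^\pm$ are the bilinear forms of operators
$$
V_l^\pm:L^2(M'^{(l)})\to L^2(M^{(l)})
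$$
whose norms are bounded uniformly in $l$. By construction these operators intertwine
multiplication by continuous functions, and $V_l^\pm=\sum_jK_j^*V_{l+1}^\pm K_j'$.

The operators $(K_1,\dots,K_N)$ and $(K_1',\dots,K_N')$ are unitary. Hence
Corollary~\ref{corScalar} applies to $V_l^-(V_l^-)^*$ and to $(V_l^-)^*V_l^+$, and
$$
V_0^-(V_0^-)^*=c_1,\qquad (V_0^-)^*V_0^+=c_2,\qquad\text{so that}\quad c_1V_0^+=c_2V_0^- .
$$
As the chains are connected, the rows $e_{[k]}$ converge. Their limits form an
orthonormal basis of $L^2(M^{(0)})$ in which multiplication by $x$ has the matrix
$J^{(0)}$. The same is true for $X'$. In these bases the matrices of $V_0^\pm$ are the
limits of \eqref{tri}. In particular the limits of $d_k$ are finite, nonzero and of
one sign, and $c_1>0$. The relation $c_1V_0^+=c_2V_0^-$ now shows that $V_0^+$ is
diagonal and that $d_k^2\to c_2/c_1$ for all $k$. So $V_0^+$ is a nonzero multiple of
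the identity matrix. Since $J^{(0)}V_0^+=V_0^+J'^{(0)}$, we get $J^{(0)}=J'^{(0)}$.
\end{proof}

\begin{lemma}\label{lemDich}
Exactly one of the following holds:
$$
\mathrm{(A)}\quad a_m\to0\ \text{ as }v(m)\to\infty;\qquad\qquad
\mathrm{(B)}\quad \inf_{m\ge1}a_m>0 .
$$
\end{lemma}

\begin{proof}
Put $x_n=a_{N^n}$. By Lemma~\ref{lemCompare}(1),
\begin{equation}\label{xn}
a_{N^ns}\asymp x_n,\quad\text{with constants that depend only on a lower bound for }a_s .
\end{equation}
In particular $a_m\asymp x_{v(m)}$, by \eqref{abounds}. So if $x_n\to0$, then (A) holds.

Otherwise $x_{n_i}\ge\delta>0$ for an increasing sequence $n_i$. By \eqref{xn},
\begin{equation}\label{return}
x_{n+n_i}\asymp x_n\quad\text{uniformly in $n\ge0$ and $i$.}
\end{equation}
We may assume that $N^{n_i}$ defines a chain $X$. Its address is $0$. By
\eqref{return}, the numbers $a_0^{(n_j)}=\lim_ix_{n_i-n_j}$ are bounded below uniformly
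in $j$. Hence $X$ is admissible.

Fix $k$. A subsequence of $N^{n_i+k}$ defines a chain $X'$ with $\tau^kX'=X$, which is
therefore admissible too. Apply Lemma~\ref{lemCompare}(2) with $n=n_i$, $s=1$ and
$s'=N^k$. It gives $x_{n_i+k}\to a_0^{(0)}\ge\delta$ along this subsequence. By
\eqref{return}, $x_k$ is bounded below by a positive constant independent of $k$. So
(B) holds.
\end{proof}

\begin{theorem}\label{thmAsym}
Let $R$ be an expanding polynomial of degree $N$ with real Julia set, and let
$\varphi$ be real analytic on $R^{-1}(I)$. Then there are continuous functions
$\ba,\bb:\Z_N\to\R$ such that the recurrence coefficients of $\mu_\varphi$ satisfy
$$
a_m-\ba(m)\to0,\qquad b_m-\bb(m)\to0\qquad\text{as }m\to\infty .
$$
\end{theorem}

\begin{proof}
We claim that the matrix $J^{(0)}$ of a chain depends only on its address $\omega$. Let
$m$ and $m'$ define two chains with address $\omega$. Choose $n\to\infty$ so slowly
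that $m\equiv m'\equiv\omega\pmod{N^{n+1}}$ and that $s=f^n(m)$ and $s'=f^n(m')$ are
positive. Then $m-m'=N^n(s-s')$ and $s\equiv s'\equiv f^n(\omega)\pmod N$.

If $\omega\notin\Z$, both chains are admissible, and we can choose $n$ so that
$N\nmid f^n(\omega)$. Then $a_s$ and $a_{s'}$ are bounded below by \eqref{abounds}, and
Lemma~\ref{lemCompare}(2) applies. If (B) holds, then all chains are connected, hence
admissible, and the same lemma applies for every $\omega$. If (A) holds and $\omega=0$,
the claim follows from Lemma~\ref{lemSplit}. The other integer addresses are reduced
to $\omega=0$ by replacing $m$ with $m-\omega$.

By the claim, the set of limit points of $(m,a_m,b_m)$ in $\Z_N\times\R^2$, as
$m\to\infty$, is the graph of a map $(\ba,\bb)$ defined on all of $\Z_N$. The graph is
compact, so the map is uniformly continuous. The distance from $(m,a_m,b_m)$ to the
graph tends to zero, and the theorem follows.
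\end{proof}

\begin{theorem}\label{thmExact}
In the setting of Theorem~\ref{thmAsym}, the sequence $(a_m,b_m)_{m\ge0}$, where
$a_0=0$, is limit periodic if and only if $\Theta\le0$. More precisely:
\begin{enumerate}
\item If $\Theta\le0$, then $a_m=\ba(m)$ and $b_m=\bb(m)$ for all $m\ge0$. The function
$\ba$ vanishes only at $0$, and the values of $\ba,\bb$ at the negative integers form
the Jacobi matrix of $\mu^*$.
\item If $\Theta>0$, then $\inf_{m\ge1}a_m>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (A) holds. For a chain with address $0$, the entries of $J^{(0)}$ are
$\ba(k)$ and $\bb(k)$, $k\in\Z$. So the conclusions of (1) follow from
Lemma~\ref{lemSplit} and \eqref{abounds}. The same lemma gives
$x_{n+1}^2/x_n^2\to e^\Theta$, where $x_n=a_{N^n}\to0$. Hence $\Theta\le0$.

Suppose that (B) holds. Then the sequence is not limit periodic, since it does not
return close to the value $a_0=0$. It remains to show that $\Theta>0$. Put $m=N^n$,
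$\rho_n=\prod_{k<n}\rho\circ R^k$, and
$$
\xi_n=p_1\circ R^n,\qquad \eta_n=\frac1{\rho_n\,(R^n)'} .
$$
Let $A_n$ be the leading coefficient of $R^n$. Then
$\langle\xi_n,p_m\rangle=\gamma_1A_n/\gamma_m$ in $L^2(\mu)$. By \eqref{selfsim} and the
Lagrange interpolation formula,
$$
\langle\eta_n,p_{m-1}\rangle=\int\sum_{R^n(x)=y}\frac{p_{m-1}(x)}{(R^n)'(x)}\,d\mu(y)
=\frac{\gamma_{m-1}}{A_n}.
$$
Therefore
\begin{equation}\label{prod}
a_m/a_1=\langle\xi_n,p_m\rangle\,\langle\eta_n,p_{m-1}\rangle .
\end{equation}
The functions $\xi_n$ are uniformly bounded on $\J$. By \eqref{selfsim} and Ruelle's
theorem, for every fixed word $w$, including the empty one,
\begin{equation}\label{eta}
e^{-n\Theta}\int_{I_w}\eta_n^2\,d\mu\to\mu^*(I_w)\int\chi_{\varphi^*}\,d\mu .
\end{equation}
So \eqref{prod} and (B) imply that $\Theta\ge0$.

Assume that $\Theta=0$. Then both factors in \eqref{prod} are bounded away from zero.
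Let $X$ be a chain defined by a subsequence of $N^n$; it is admissible by (B). Put
$\nu=\tr M^{(0)}$. Apply the Cauchy--Schwarz inequality to the two factors on each
$I_w$, $w\in W_k$, and let $n\to\infty$, using \eqref{eta}. We get $c>0$ such that
$$
\sum_{w\in W_k}\sqrt{\mu(I_w)\nu(I_w)}\ge c,\qquad
\sum_{w\in W_k}\sqrt{\mu^*(I_w)\nu(I_w)}\ge c\qquad\text{for all }k .
$$
Two finite measures on $\J$ are mutually singular exactly when such sums tend to zero.
So $\nu$ is singular neither to $\mu$ nor to $\mu^*$.

The restriction of $\mu$ to $I_j$ is equivalent to the image of $\mu$ under $g_j$.
Hence the parts of the measures $M^{(l)}$ that are absolutely continuous with respect
to $\mu$ form a state, and this state is nonzero. By Theorem~\ref{thmUnique},
$\nu\ll\mu$. It follows that $\mu$ and $\mu^*$ are not mutually singular. But by
Ruelle's theorem, the equality $\Theta=0$ and \eqref{length},
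$$
\sum_{w\in W_k}\sqrt{\mu(I_w)\mu^*(I_w)}\lesssim\sum_{w\in W_k}\max_I|g_w'|\to0 .
$$
This contradiction shows that $\Theta>0$.
\end{proof}

\section{Hausdorff measure and the polynomial of the Sierpi\'nski gasket}\label{s6}

We write $P_t=P(-t\log|R'|)$. For the potential $-t\log|R'|$ we have
$\Theta=P_t+P_{2-t}$, which is a convex function of $t$, symmetric about $t=1$.

\begin{theorem}\label{thmHaus}
Let $R$ be an expanding polynomial with real Julia set. For $0\le t\le2$ the Gibbs
measure of $-t\log|R'|$ has a limit periodic Jacobi matrix. In particular, so does the
normalized Hausdorff measure on $\J$.
\end{theorem}

\begin{proof}
Let $y$ be the midpoint of $I$, and let $R^n(x)=y$. The normal derivative of $G$ on $I$
is smallest at $y$. Taking normal derivatives at $x$ in the inequality
$G\circ R^n\ge N^nG$ from \eqref{green}, we get $|(R^n)'(x)|\ge N^n$. Hence
$P_2\le-\log N=-P_0$. By convexity $\Theta\le0$ for $0\le t\le2$, and
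Theorem~\ref{thmExact} applies.

If $t\in(0,1)$ is the Hausdorff dimension of $\J$, then the $t$-dimensional Hausdorff
measure of $\J$ is positive and finite, and after normalization it is the Gibbs measure
of $-t\log|R'|$; see \cite{PU}.
\end{proof}

\begin{example}
The polynomial of the Sierpi\'nski gasket is $R(z)=z(5-4z)$; see \cite{T}. Here
$I=[0,\frac54]$, the critical value is $\frac{25}{16}$, and $\sqrt5\le|R'|\le5$ on
$R^{-1}(I)$. The fixed points $0$ and $1$ have multipliers $5$ and $-3$. So
$$
P_t+P_{2-t}\ge-t\log3-(2-t)\log5,
$$
which is positive for $t>\log25/\log\frac53$. Hence there is $t_*\in[2,6.31]$ such that
the Jacobi matrix is limit periodic exactly when $2-t_*\le t\le t_*$.

For the Bernoulli measure that gives weights $p$ and $1-p$ to the two branches,
$$
-\log\big(25p(1-p)\big)\le\Theta\le-\log\big(5p(1-p)\big).
$$
So its Jacobi matrix is limit periodic if $p(1-p)\ge\frac15$, and is only
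asymptotically so if $p(1-p)<\frac1{25}$.
\end{example}

For $\omega\in\Z_N$ let $\mathbf J_\omega$ be the Jacobi matrix on $\ell^2(\Z)$ with
entries $\ba(\omega+k)$ and $\bb(\omega+k)$.

\begin{corollary}
For every $\varphi$ and $\omega$, the limit periodic operator $\mathbf J_\omega$ has
spectrum $\J$, and its density of states is the balanced measure $\kappa$ of $R$.
\end{corollary}

\begin{proof}
Iterating the first estimate of Lemma~\ref{lemGrowth}, we get
$\gamma_m^{1/m}\to|A|^{1/(N-1)}$, which is the reciprocal of the capacity of $\J$. So
$\mu$ is regular in the sense of \cite{ST}. The normalized zero counting measures of
$p_m$ then converge to the equilibrium measure of $\J$ \cite{ST}, which is $\kappa$
\cite{Br}. By Theorem~\ref{thmAsym} this limit is the density of states of
$\mathbf J_\omega$. The spectrum of an almost periodic Jacobi matrix is the support of
its density of states.
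\end{proof}

\begin{remark}
Suppose, as in \cite{T}, that $R(0)=0$ and $\J\subset\R_+$. The poles of the zeta
function of $R$ in the right half plane, and the Mellin transform discussed in
\cite{T}, are expressed there through integrals against $\kappa$. By the corollary these
integrals are traces per site of functions of $\mathbf J_\omega$, whichever potential is
chosen.
\end{remark}

\begin{remark}
The expansion hypothesis cannot be dropped from Theorem~\ref{thmHaus}. The polynomial
$2z(2-z)$, which corresponds to the Riemann zeta function in \cite{T}, has Julia set
$[0,2]$, and its balanced measure has $a_m=\frac12$ for all $m\ge2$ but
$a_1=\frac1{\sqrt2}$. Our proof uses the analyticity of $\varphi$ and gives no rate in
Theorem~\ref{thmAsym}. We do not know whether Theorems~\ref{thmAsym} and \ref{thmExact}
extend to H\"older potentials. They make no claim about the affine Cantor measures of
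\cite{M,KS}.
\end{remark}

\end{document}
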